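\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}
\title{On the Gap between Pathwise and Path-by-Path Uniqueness for SDE with Bounded Drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give an exact criterion for Davie's theorem to hold for scalar equations with additive L\'evy noise. Suppose that the characteristic exponent $\psi$ satisfies $\re\psi(\xi)\asymp|\psi(\xi)|\asymp\xi v(\xi)$ at infinity, with $v$ non-decreasing. Then path-by-path uniqueness holds for every bounded Borel autonomous drift if and only if $\int_1^\infty \xi|\psi(\xi)|^{-2}\,d\xi<\infty$. When the integral diverges, as it does for the Cauchy process, there is a bounded drift which vanishes Lebesgue almost everywhere, has a unique adapted solution, and has, for almost every path of the noise, a set of solutions that is dense in a whole ball of Lipschitz deformations of that path.
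\end{abstract}

\section{Introduction}

Let $L$ be a real L\'evy process on a complete probability space $(\Omega,\mathcal F,P)$, with $\E e^{i\xi L_t}=e^{-t\psi(\xi)}$, and let $b\colon\R\to\R$ be a Borel function. We are concerned with the stochastic differential equation (sde)
\begin{equation}\label{sde}
X_t=\int_0^t b(X_s)\,ds+L_t\ ,\quad t\ge0\ .
\end{equation}
A non-zero initial value would only translate $b$. For each fixed path of $L$, the function $y=X-L$ solves the ordinary differential equation (ode)
\begin{equation}\label{ode}
y_t=\int_0^t b(L_s+y_s)\,ds\ .
\end{equation}

We call a process \emph{adapted} if it is adapted to a filtration for which $L$ is a L\'evy process. \emph{Pathwise uniqueness} means that two solutions of (\ref{sde}) adapted to the same such filtration are indistinguishable. \emph{Path-by-path uniqueness} means that, for almost every path of $L$, equation (\ref{ode}) has exactly one solution on each interval $[0,T]$. The second property is stronger, because it also excludes solutions that depend on the future of the noise.

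Davie \cite{Da} proved path-by-path uniqueness for Brownian noise and every bounded Borel drift. His theorem has been extended to integrable drifts \cite{ALL} and to fractional Brownian motion \cite{CG,BLM}. For pure jump noises, the result of reference is due to Priola \cite{Pr}. It requires a H\"older drift, of exponent greater than $1-\alpha/2$ in the $\alpha$-stable case. On the line, pathwise uniqueness needs much less: since the work of Tanaka, Tsuchiya and Watanabe \cite{TTW} it is known to hold for all bounded Borel drifts when the noise is symmetric stable of index $\alpha>1$.

Alabert and Le\'on \cite{AL}, who obtained path-by-path uniqueness for several classes of scalar drifts and noises, asked whether the gap between the two notions can always be closed; see also Flandoli \cite{Fl}. Shaposhnikov and Wresch \cite{SW} showed that it cannot in dimension $d\ge2$, and Anzeletti \cite{An} did the same for $d=1$. Their drifts are unbounded and time-dependent, and are assembled from the singularities of Bessel bridges. These examples do not tell whether a gap can occur for a bounded drift, nor what property of the noise rules it out.

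We answer both questions for equation (\ref{sde}). Under a regularity assumption on $\psi$, we prove that \emph{path-by-path uniqueness holds for all bounded Borel drifts if and only if}
\begin{equation}\label{crit}
\int_1^\infty\frac{\xi}{|\psi(\xi)|^2}\,d\xi<\infty\ .
\end{equation}
In particular, Davie's theorem is valid on the line for all stable noises of index $\alpha>1$, with no continuity of the drift. It fails for the Cauchy process. If $\psi(\xi)\asymp\xi\log^\gamma\xi$ and $0<\gamma\le\frac12$, then every bounded Borel drift enjoys pathwise uniqueness, but each of them loses path-by-path uniqueness after a suitable change on a Lebesgue null set.

The following heuristic explains the square in (\ref{crit}). Write $|\psi(\xi)|\approx\xi v(\xi)$. The phase $\xi L_t$ modulo $2\pi$ is renewed about $\xi v(\xi)$ times per unit time. A perturbation $y$ whose slope oscillates with amplitude $a$ can shift this phase about $a\xi$ times per unit time. If $y$ knows the future, it can thereby bias the phase by $(a/v(\xi))^{1/2}$. Doing this at every frequency $2^k$ drives $L+y$ into a null set when $\sum a_k/v(2^k)=\infty$, whereas a bounded slope requires $\sum a_k^2<\infty$. The two demands are compatible exactly when $\sum v(2^k)^{-2}=\infty$.

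Several ingredients are borrowed. Comparing the extremal solutions after showing that they are adapted is the strategy of \cite{AL}. The $L^2$ perturbation argument of Lemma \ref{adapted} goes back to \cite{TTW}. The use of an occupation estimate that is uniform over Lipschitz perturbations comes from \cite{Da}. To prove such an estimate under the sharp condition, we combine the exponential martingales of Donsker and Varadhan \cite{DV} with the principle that mutual information controls the bias of a data-dependent choice (see, e.g., \cite{RZ}). The null sets of the counterexample are detected by lacunary cosine sums, as in the theory of Riesz products \cite{Zy}.

Section \ref{main} contains the proofs: sufficiency of (\ref{crit}) is Theorem \ref{unique}, and necessity is Theorem \ref{nonunique}. In Section \ref{examples} we apply them to stable noises and to logarithmic perturbations of the Cauchy process.

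\section{Main results}\label{main}

Let $v\colon[1,\infty)\to(0,\infty)$ be non-decreasing, and let $v_\infty\le\infty$ be its limit at infinity. We will refer to the following hypotheses:
\begin{enumerate}
\item[H1.] $\re\psi(\xi)\ge\xi v(\xi)$ for $\xi\ge1$.
\item[H2.] $|\psi(\xi)|\le C_0\,\xi v(\xi)$ for $\xi\ge1$ and some constant $C_0$.
\item[H3.] $\sum_{k\ge0}v(2^k)^{-2}<\infty$.
\end{enumerate}
Under H1 and H2, hypothesis H3 is equivalent to (\ref{crit}). Under H1, the variable $L_t$ has a density for every $t>0$.

We denote by $\K_R$ the set of $R$-Lipschitz functions vanishing at $0$, on the time interval under consideration, with the topology of locally uniform convergence. It is compact and convex, and it contains all solutions of (\ref{ode}) if $|b|\le R$. The circle $\T=\R/2\pi\mathbb Z$ carries the normalized Lebesgue measure $|\cdot|$, and its subsets are identified with periodic subsets of $\R$. The centred Gaussian density of variance $\varepsilon^2$ is $\gamma_\varepsilon$, and $(\mathcal F_t)$ is the completed filtration of $L$.

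\subsection{Uniqueness}

We start with adapted solutions.

\begin{lemma}\label{adapted}
Assume H1 and let $0<R<v_\infty/2$.
\begin{enumerate}
\item[i)] If $y$ is an adapted process with paths in $\K_R$, then $L+y$ almost surely spends zero time in any given Lebesgue null set.
\item[ii)] If $|b|\le R$, pathwise uniqueness holds for (\ref{sde}).
\end{enumerate}
\end{lemma}

\begin{proof}
By H1 we can fix $\lambda>0$ such that $|\lambda+\psi(\xi)|\ge\max(\lambda,2R|\xi|)$ for all $\xi$. Put $X=L+y$ and define finite measures on $\R$ by
\[
\mu(f)=\E\int_0^\infty e^{-\lambda t}f(X_t)\,dt\ ,\qquad
\nu(f)=\E\int_0^\infty e^{-\lambda t}y'_tf(X_t)\,dt\ .
\]
Then $|\nu|\le R\mu$. It\^o's formula for $e^{-\lambda t+i\xi X_t}$ gives
\begin{equation}\label{fourier}
(\lambda+\psi(\xi))\,\hat\mu(\xi)=1+i\xi\,\hat\nu(\xi)\ .
\end{equation}
Since $(\lambda+\psi)^{-1}\in L^2(\R)$, Plancherel's theorem yields $\|\mu*\gamma_\varepsilon\|_2\le C+\frac12\|\mu*\gamma_\varepsilon\|_2$, with $C$ independent of $\varepsilon$. Hence $\mu$ has a density in $L^2(\R)$, which proves i).

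If $X$ is a solution, then $\nu=b\mu$. By (\ref{fourier}), the difference $m$ of the densities associated with two adapted solutions satisfies $\|m\|_2\le\frac12\|m\|_2$. So $\mu$ is the same for all adapted solutions. Now, the maximum and the minimum of two solutions of (\ref{ode}) are solutions, because two Lipschitz functions have equal derivatives almost everywhere on the set where they agree. Integrating a bounded strictly increasing $f$ against $\mu$, we see that the maximum and the minimum of two adapted solutions coincide.
\end{proof}

Our next goal is to remove adaptedness from statement i). In Lemma \ref{info} and Proposition \ref{occupation} we assume H1 and H3. Multiplying $v$ by a small constant, we may also assume there that $v(1)\le1$. Define
\[
w_k=\min_{0\le j\le k}2^{(k-j)/2}v(2^j)\ ,\qquad k\ge0\ .
\]
Then $w_k\le w_{k+1}\le\sqrt2\,w_k$. Moreover $\sum_k w_k^{-2}<\infty$, because $w_k^{-2}\le\sum_{j\le k}2^{j-k}v(2^j)^{-2}$. If $2^j\le|n|<2^{j+1}$, then $\re\psi(n)\ge2^jw_j$. Distinguishing the cases $j\ge k$ and $j<k$, we obtain
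\begin{equation}\label{lower}
\re\psi(n)\ge\tfrac14\,2^kw_k\min(1,4^{-k}n^2)\ ,\quad n\in\mathbb Z,\ k\ge0\ .
\end{equation}

The mutual information $I(A;B)$ is the relative entropy of the law of $(A,B)$ with respect to the product $Q$ of its marginals. We need three standard facts (see \cite{CT,DV}):
\begin{itemize}
\item For bounded measurable $Z$, one has $\E Z(A,B)\le I(A;B)+\log\int e^Z\,dQ$.
\item If $A\to B\to B'$ is a Markov chain, then $I(A;B')\le I(B;B')$ and $I(A;B')\le I(A;B)$.
\item If $(g_n)$ are independent standard normal variables, independent of the random sequence $(\alpha_n)$, then
$I\big((\alpha_n);(\alpha_n+s_ng_n)\big)\le\frac12\sum_n\log(1+s_n^{-2}\E\alpha_n^2)$ for any numbers $s_n>0$.
\end{itemize}

The following lemma says that a Lipschitz path, observed with precision $2^{-k}$, reveals little about the noise.

\begin{lemma}\label{info}
Let $y$ be any random element of $\K_R$ on $[0,1]$, not necessarily adapted. For each $k\ge0$ there are a number $I_k$ and, on an extension of the probability space, a process $W^k$ such that:
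\begin{enumerate}
\item[i)] $W^k$ is independent of $(L,y)$, and each $W^k_t$ is standard normal.
\item[ii)] The mutual information between $L$ and any finite collection of values of $y+2^{-k}W^k$ is at most $I_k$.
\item[iii)] $\sum_k I_k/(2^kw_k)\le C$, where $C$ depends only on $v$ and $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $y_t=\sum_{n\ge0}\alpha_n\cos\pi nt$; the series converges uniformly. Write $\bar n=n+1$ and $e_n=\bar n^2\E\alpha_n^2$. Parseval's identity for $y'$ and the bound $|\alpha_0|\le R$ give $\sum_n e_n\le CR^2$. The numbers $m_k=2^k/w_k$ satisfy $m_k\ge1$ and $m_{k+1}\ge\sqrt2\,m_k$.

Fix $k$, and abbreviate $m=m_k$, $w=w_k$. Let $\sigma_n^2$ be proportional to $m^{-1}(1+n/m)^{-3/2}$, with $\sum_n\sigma_n^2=1$. The proportionality constant lies between $\frac13$ and $\frac12$. With independent standard normal variables $g_n,g'_n$, set
\[
W^k_t=\sum_{n\ge0}\sigma_n(g_n\cos\pi nt+g_n'\sin\pi nt)\ .
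\]
Then i) holds. Each value of $y+2^{-k}W^k$ is almost surely a function of $(\alpha_n+2^{-k}\sigma_ng_n)_n$ and of the independent sequence $(g'_n)$. Therefore ii) holds with
\[
I_k=\frac12\sum_n\log(1+r_n)\ ,\qquad
r_n=\frac{4^k\E\alpha_n^2}{\sigma_n^2}\le Ce_n\frac{m^3w^2}{\bar n^2}\Big(1+\frac nm\Big)^{3/2}.
\]
For $\bar n>m$ we use $\log(1+r_n)\le r_n\le Ce_nmw^2(m/\bar n)^{1/2}$. For $\bar n\le m$ we have $r_n\le C(m/\bar n)^3\cdot e_n\bar nw^2$, and we use $\log(1+AB)\le\log(1+A)+B$, together with $\sum_{\bar n\le m}\log(1+C(m/\bar n)^3)\le Cm$. Since $2^kw=mw^2$, we arrive at
\[
\frac{I_k}{2^kw_k}\le\frac C{w_k^2}+C\sum_ne_n\min\Big\{\frac{\bar n}{m_k},\Big(\frac{m_k}{\bar n}\Big)^{1/2}\Big\}\ .
\]
The geometric growth of $m_k$ makes the sum over $k$ of the last minimum bounded uniformly in $n$. This gives iii).
\end{proof}

\begin{proposition}\label{occupation}
Assume H1 and H3. For all $R,T>0$ there is a constant $C$ such that, for every non-empty open set $O\subset\T$,
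\[
\E\sup_{y\in\K_R}\int_0^T\ind_O(L_t+y_t)\,dt\le\frac C{\log(e/|O|)}\ .
\]
\end{proposition}

\begin{proof}
A linear change of time reduces the statement to $T=1$. The integral is lower semicontinuous in $y$, so the supremum may be taken over a countable dense set. It is therefore enough to bound $\mu(O)$, where
\[
\mu(A)=\E\int_0^1\ind_A(X_t)\,dt\ ,\quad A\subset\T\ ,\qquad X=L+y\ ,
\]
and $y$ is an arbitrary random element of $\K_R$. No constant below depends on $y$.

Let $p_k$ be the density on $\T$ of $\mu*\gamma_{2^{-k}}$, and put $q_k=1+p_k$ and $f_k=\sqrt{q_k}$. For a smooth positive $q$ on $\T$, let $J(q)=\int_\T (q')^2/q$ be its Fisher information. By convexity, $J$ does not increase under convolution with a probability measure. We will show that the numbers $J_k=4^{-k}J(q_k)$ have a bounded sum.

\medskip\noindent{\sc Step 1:} \emph{For every $k\ge0$,}
\begin{equation}\label{energy}
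\sum_{n\in\mathbb Z}\re\psi(n)\,|\hat f_k(n)|^2\le I_k+C(1+k)+R\,2^k\sqrt{J_k}\ .
\end{equation}

Write $f=f_k$, $u=\log f$ and $Y=y+2^{-k}W^k$. Let $(P_t)$ and $\mathcal A$ be the semigroup and the generator of $L$. For a partition $t_i=ih$ of $[0,1]$, consider the bounded variable
\[
Z=\sum_i\Big[u(L_{t_{i+1}}+Y_{t_i})-\log P_hf(L_{t_i}+Y_{t_i})\Big]\ .
\]
If $L$ and $Y$ were independent, $e^Z$ would have expectation $1$, by the Markov property. Thus $\E Z\le I_k$.

We have $\log P_hf=u+h\,\mathcal Af/f+O(h^2)$ uniformly on $\T$. Averaging over $W^k$ amounts to convolving with $\gamma_{2^{-k}}$, an operation we denote by a bar. Hence
\[
\E Z=\E\sum_i\big[\bar u(L_{t_{i+1}}+y_{t_i})-\bar u(X_{t_i})\big]-h\sum_i\E\,\overline{(\mathcal Af/f)}(X_{t_i})+O(h)\ .
\]
The first sum equals
\[
\bar u(X_1)-\bar u(X_0)-\sum_i\int_{t_i}^{t_{i+1}}\bar u'(L_{t_{i+1}}+y_s)\,y_s'\,ds\ .
\]
Letting $h\to0$, and using that $u\ge0$ and that $L$ is c\`adl\`ag, we get
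\[
-\int_\T\frac{\mathcal Af}f\,p_k\le I_k+\|u\|_\infty+R\int_\T|u'|\,p_k\ .
\]
Here $\|u\|_\infty\le C(1+k)$, since $p_k\le C2^k$, and $\int|u'|p_k\le\frac12\int|q_k'|\le J(q_k)^{1/2}$. As $p_k=f^2-1$, the left-hand side equals $-\int f\mathcal Af+\int\mathcal Af/f$. The first of these terms is the left-hand side of (\ref{energy}). The second is non-negative, because Jensen's inequality gives $\mathcal Af/f\ge\mathcal Au$, and $\int\mathcal Au=0$. This proves (\ref{energy}).

\medskip\noindent{\sc Step 2:} \emph{For every $k\ge1$,}
\begin{equation}\label{fisher}
J_{k-1}\le C\sum_n\min(1,4^{-k}n^2)\,|\hat f_k(n)|^2\ .
\end{equation}

Let $\varepsilon=2^{-k}$, $q=q_k$ and $f=f_k$. Then
\[
(q*\gamma_\varepsilon)'(x)=\frac1{2\varepsilon^2}\int_\R z\,\gamma_\varepsilon(z)\big(f(x+z)^2-f(x-z)^2\big)\,dz\ .
\]
Factoring the difference of squares and applying the Cauchy--Schwarz inequality, we find
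\[
J(q*\gamma_\varepsilon)\le\varepsilon^{-4}\int_\R z^2\gamma_\varepsilon(z)\,\|f(\cdot+z)-f(\cdot-z)\|_2^2\,dz
\le C\varepsilon^{-2}\sum_n\min(1,\varepsilon^2n^2)|\hat f(n)|^2\ .
\]
Since $q_{k-1}$ is a further convolution of $q*\gamma_\varepsilon$, inequality (\ref{fisher}) follows. It shows in particular that the sequence $J_k$ is bounded, because $\int f_k^2=2$.

\medskip\noindent{\sc Step 3:} \emph{Conclusion.}

From (\ref{lower}), (\ref{energy}) and (\ref{fisher}),
\[
J_{k-1}\le C\,\frac{I_k+1+k}{2^kw_k}+\frac{CR\sqrt{J_k}}{w_k}
\le C\,\frac{I_k+1+k}{2^kw_k}+\frac{C}{w_k^2}+\frac12J_k\ .
\]
Sum over $1\le k\le K$ and absorb the terms $\frac12J_k$, using that $J_K$ is bounded. By Lemma \ref{info}, we obtain $\sum_kJ_k\le C$.

Along the heat flow $q(s)=1+\mu*\gamma_{\sqrt s}$, an integration by parts gives de Bruijn's identity $\frac d{ds}\int q\log q=-\frac12J(q)$. Therefore
\[
\int q_k\log q_k\le\int q_0\log q_0+\frac32\sum_{j=1}^kJ_j\le C\ .
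\]
Splitting $O$ according to whether $p_k\le|O|^{-1/2}$ or not, we get $\int_Op_k\le|O|^{1/2}+C/\log(1+|O|^{-1/2})$. Finally, $\mu(O)\le\liminf_k\int_Op_k$ because $O$ is open.
\end{proof}

We can now prove the first of our two main results.

\begin{theorem}\label{unique}
Assume H1 and H3, and let $b$ be a Borel function with $|b(x)|\le C(1+|x|)$. Then path-by-path uniqueness holds for (\ref{sde}), and the solution is $(\mathcal F_t)$-adapted.
\end{theorem}

\begin{proof}
Suppose first that $|b|\le R$. By Lusin's theorem there are decreasing open sets $O_j\subset\R$, with Lebesgue measure tending to zero, and continuous functions $b_j$ such that $|b_j|\le R$ and $b_j=b$ outside $O_j$. Apply Proposition \ref{occupation} to the projections of $O_j$ on $\T$. By monotonicity in $j$, we have almost surely, for all $T$,
\[
\lim_{j\to\infty}\ \sup_{y\in\K_R}\int_0^T|b-b_j|(L_t+y_t)\,dt=0\ .
\]
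Fix such a path of $L$, and work on $[0,\infty)$. The map $\Gamma\colon\K_R\to\K_R$ given by $(\Gamma y)_t=\int_0^tb(L_s+y_s)\,ds$ is a uniform limit of continuous maps, hence continuous. By the Schauder--Tychonoff theorem it has a fixed point. The same theorem, applied to the elements of $\K_R$ that agree with a given solution on $[0,t]$, shows that every solution on $[0,t]$ extends to $[0,\infty)$.

The set of global solutions is compact and stable under maxima and minima. So it has a greatest element $\overline y$ and a least element $\underline y$, which are the solutions maximizing and minimizing $\int_0^\infty e^{-t}y_t\,dt$. By the extension property,
\[
\overline y_t=\sup\{y_t:\ y\in\K_R,\ \Gamma y=y\text{ on }[0,t]\}\quad\text{a.s.}
\]
The constraint is jointly measurable in $y$ and $(L_s)_{s\le t}$. The measurable projection theorem then shows that $\overline y_t$ is $\mathcal F_t$-measurable, and the same is true of $\underline y_t$. Hypothesis H3 forces $v_\infty=\infty$, so Lemma \ref{adapted} applies and $\overline y=\underline y$ almost surely.

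If $b$ has linear growth, Gronwall's lemma gives, for each path of $L$ and each $T$, a common bound on $[0,T]$ for all solutions with drift $b$ or $b\ind_{[-n,n]}$, $n\ge1$. For large $n$ the two equations therefore have the same solutions on $[0,T]$, and the bounded case applies.
\end{proof}

\subsection{Non-uniqueness}

Throughout this subsection H1 and H2 hold, H3 fails, and $R>0$ is fixed. The positive constants $c$ and $C$ depend only on $\psi$, $v$ and $R$. The inequality $|\psi(2\xi)|\le4|\psi(\xi)|$, valid for every L\'evy exponent, gives
\begin{equation}\label{doubling}
v(2\xi)\le Cv(\xi)\ .
\end{equation}

We work on the time interval $[0,1]$. Let $\PP=P\otimes dt$ on $\Omega\times[0,1]$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the scalar product and the norm of $L^2(\PP)$. For an interval $I$, we write $\operatorname{av}_I$ for the average over $I$ and $\E_I$ for the conditional expectation given $\mathcal F_{\inf I}$. The \emph{tent} over $I$ is $\tau_I(t)=\operatorname{dist}(t,\R\setminus I)/|I|$, where $|I|$ is the length of $I$.

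\begin{lemma}\label{blocks}
Let $\xi\ge1$ and divide $[0,1]$ into $n$ equal blocks $I$. Suppose that $\theta^2:=n/\re\psi(\xi)\le1$. For a deterministic Borel function $h\colon[0,1]\to\mathbb C$ with $|h|\le H$, put $Z_I(h)=\operatorname{av}_I(he^{i\xi L})$.
\begin{enumerate}
\item[i)] $|\E_IZ_I(h)|\le H\theta^2$ and $\E_I\exp\big(c|Z_I(h)|^2/(H\theta)^2\big)\le2$.
\item[ii)] For a finite family $\mathcal H$ of such functions,
\[
\E\max_{h\in\mathcal H}\frac1n\sum_I|Z_I(h)|^2\le CH^2\theta^2\Big(1+\frac{\log\#\mathcal H}n\Big)\ .
\]
\item[iii)] Let $y$ be deterministic and affine on $I$, with $|y'|\le R+1$. Put $\Theta=\xi(L+y)$ and
\[
U_I=\operatorname{av}_I(\cos\Theta\cos\tau_I)\ ,\qquad V_I=\operatorname{av}_I(\sin\Theta\sin\tau_I)\ ,
\]
so that $\operatorname{av}_I\cos(\Theta\pm\tau_I)=U_I\mp V_I$. If $\theta$ is smaller than a suitable constant, then $\E_I(U_I+|V_I|)\ge c\theta$.
\end{enumerate}
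\end{lemma}

\begin{proof}
For $s<t$, the modulus of $\E[e^{i\xi L_t}\mid\mathcal F_s]$ is $e^{-(t-s)\re\psi(\xi)}$. This gives the first bound in i). Cut $I$ into $\lceil\theta^{-2}\rceil$ equal steps. For the same reason, the martingale of conditional expectations of $Z_I(h)$ along these steps has increments bounded by $3H\theta^2$. The Azuma--Hoeffding inequality gives the second bound.

By successive conditioning, $\E\exp\big(c\sum_I|Z_I(h)|^2/(H\theta)^2\big)\le2^n$. Summing over $h\in\mathcal H$ and applying Jensen's inequality proves ii).

For iii), let $g=\sin\tau_I$, $Z=\operatorname{av}_I(ge^{i\Theta})$ and $z=\psi(\xi)-i\xi y'$. The function $g$ is $n$-Lipschitz on $\R$ and vanishes outside $I$. By H1 and H2, $|z|\le C\re z$, so $\re(1/z)\ge c/\re\psi(\xi)$. Consequently,
\[
\E_I|Z|^2=2n^2\re\int_Ig(s)\int_0^\infty g(s+r)e^{-zr}\,dr\,ds
=2n^2\re\frac1z\int_Ig^2+O(\theta^4)\ge c\theta^2-C\theta^4\ .
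\]
Writing $\Theta_s+\Theta_t=2\Theta_s+(\Theta_t-\Theta_s)$ for $s<t$, we also have
\[
|\E_IZ^2|\le\frac{2n^2}{\re\psi(2\xi)\,\re\psi(\xi)}\le C\theta^4\ .
\]
Since $V_I^2=\frac12(|Z|^2-\re Z^2)$, it follows that $\E_IV_I^2\ge c\theta^2$ for small $\theta$. By i), $\E_IV_I^4\le C\theta^4$, and H\"older's inequality gives $\E_I|V_I|\ge c\theta$. Finally, $|\E_IU_I|\le\theta^2$, again by i).
\end{proof}

By a \emph{simple path} we mean a random function with finitely many possible values, each of which is continuous, vanishes at $0$, and is piecewise affine with dyadic breakpoints. No adaptedness is required. If $y$ is simple, the law of $L_t+y_t$ under $\PP$ is absolutely continuous. In particular, if $A\subset\T$ is a finite union of arcs, then
\begin{equation}\label{stable}
\lim_{d\to0}\PP\big(\operatorname{dist}(L+y,\partial A)\le d\big)=0\ .
\end{equation}

The next proposition is the core of the construction. It steers a definite proportion of the trajectory into an arbitrarily small deterministic set, at an arbitrarily small cost in slope.

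\begin{proposition}\label{steer}
There is $\kappa>0$ with the following property. Let $y$ be a simple path with $|y'|\le R$, let $F\subset\Omega\times[0,1]$ be measurable, and let $0<\eta<1$. Then there are a simple path $\rho$ with $|\rho'|\le\eta$, vanishing on any prescribed finite set of dyadic points, and a finite union of arcs $A\subset\T$ with $|A|\le\eta$, such that
\[
\PP\big(F\cap\{L+y+\rho\in A\}\big)\ge\kappa\,\PP(F)^2-\eta\ .
\]
\end{proposition}

\begin{proof}
By approximation, we may assume that the section $F_\omega$ takes finitely many values, each a finite union of dyadic intervals, and that $\beta=\PP(F)>0$. We then prove the lower bound $\kappa\beta^2$. We use four parameters, to be chosen in this order: a large power of two $M$, a large number $\Lambda_0\ge1$, a small negative power of two $\delta$, and a large integer $k_0$. The constants $c,C$ do not depend on them, nor on $y,F,\eta$.

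\medskip\noindent{\sc Step 1:} \emph{The scales.}

Since H3 fails, $\xi/v(\xi)$ is unbounded along the powers of two. Let $\xi_k$ be the first power of two with $\xi_k/v(\xi_k)\ge M^k$, and put $v_k=v(\xi_k)$. For large $k$,
\begin{equation}\label{scales}
M^kv_k\le\xi_k<2M^kv_k\ ,\qquad\text{and hence}\qquad\xi_k/\xi_j\le2M^{k-j}\quad(j\ge k)\ .
\end{equation}
A power of two $\xi\in[\xi_k,\xi_{k+1})$ satisfies $\xi\ge M^kv_k$ and $v(\xi)\ge\max(v_k,\xi M^{-k-1})$. The sum of $v(\xi)^{-2}$ over these $\xi$ is therefore at most $(3+\log_2M)v_k^{-2}$. It follows that $\sum_kv_k^{-2}=\infty$.

Put
\[
n_k=\delta M^k\ ,\qquad\theta_k=\sqrt\delta/v_k\ ,\qquad\Lambda=\sum_{k=k_0}^{k_1}\theta_k^2\ .
\]
The $\theta_k$ are uniformly small when $\delta$ is small, so we can choose $k_1$ with $\Lambda_0\le\Lambda\le\Lambda_0+1$. By H1, H2, (\ref{doubling}) and (\ref{scales}),
\begin{equation}\label{theta}
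c\theta_k^2\le\frac{n_k}{\re\psi(\xi)}\le C\theta_k^2\quad\text{for }\xi\in[\xi_k/2,2\xi_k]\ ,\qquad
\frac{n_k}{\xi_k}\le\sqrt\delta\,\theta_k\ .
\end{equation}
The \emph{blocks of level $k$} are the $n_k$ dyadic intervals of length $1/n_k$, and $\Pi_k$ denotes averaging in time over these blocks. We take $k_0$ so large that the grid of level $k_0$ contains the prescribed points and all possible breakpoints of $y$ and $F$. We also require that $n_{k_0-1}\ge1$ and that the number of values of $(y,F)$ be at most $\exp(n_{k_0-1})$.

\medskip\noindent{\sc Step 2:} \emph{The perturbation.}

Set $y^{k_0-1}=y$ and define $y^k$, for $k_0\le k\le k_1$, as follows. The path $y^{k-1}$ is affine on each block $I$ of level $k$. Call $I$ \emph{active} if $|(y^{k-1}-y)'|\le\eta/2$ on $I$. On an inactive block, let $y^k=y^{k-1}$. On an active block, let $y^k=y^{k-1}\pm\tau_I/\xi_k$, with the sign for which
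\[
\operatorname{av}_I\cos\big(\xi_k(L+y^k)\big)=U_I+|V_I|\ .
\]
Here $U_I,V_I$ are as in Lemma \ref{blocks}, with $\Theta=\xi_k(L+y^{k-1})$. This choice of sign looks into the future.

Put $\rho=y^{k_1}-y$, $X=L+y+\rho$ and $c_k=\cos(\xi_kX)$. By (\ref{theta}), for small $\delta$ we have $|(y^k-y)'|\le\eta$ for all $k$. The derivatives of the tents are orthogonal Haar functions. Hence, whatever the signs, $\int_0^1|(y^k-y)'|^2\le\delta\Lambda$. The inactive blocks of any level thus have total length at most $4\delta\Lambda/\eta^2$.

Let $\mathcal Y_k$ be the set of all histories $(F,y,y^{k_0},\dots,y^k)$ that can be produced by arbitrary choices of signs. Then
\begin{equation}\label{count}
\log\#\mathcal Y_k\le n_{k_0-1}+\sum_{j=k_0}^kn_j\le2n_k\ ,\quad k\ge k_0-1\ .
\end{equation}

\medskip\noindent{\sc Step 3:} \emph{For $\xi\in[\xi_k/2,2\xi_k]$,}
\begin{equation}\label{chain}
\big\|\Pi_k\big(e^{i\xi X}-e^{i\xi(L+y^k)}\big)\big\|\le CM^{-1/2}\theta_k\ ,\qquad\|\Pi_ke^{i\xi X}\|\le C\theta_k\ .
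\end{equation}

For $j>k$, apply Lemma \ref{blocks} ii) to the functions $h=e^{i\xi y^j}-e^{i\xi y^{j-1}}$, indexed by $\mathcal Y_j$. They are bounded by $\xi_k/\xi_j\le2M^{k-j}$. By (\ref{count}),
\[
\big\|\Pi_k\big(e^{i\xi(L+y^j)}-e^{i\xi(L+y^{j-1})}\big)\big\|\le CM^{k-j}\theta_k(1+2M^{j-k})^{1/2}\le CM^{(k-j)/2}\theta_k\ .
\]
Summing over $j$ gives the first inequality. The second follows by one more application of the lemma, with $h=e^{i\xi y^k}$.

\medskip\noindent{\sc Step 4:} \emph{For $M$ large and $\delta$ small,}
\begin{equation}\label{mean}
\langle\ind_F,c_k\rangle\ge c\beta\theta_k\ ,\quad k_0\le k\le k_1\ .
\end{equation}

Freeze a deterministic history in $\mathcal Y_{k-1}$. For a block $I$ of level $k$, let $B_I=U_I+|V_I|$ if $I$ is active, and $B_I=\operatorname{av}_I\cos\Theta$ otherwise. By Lemma \ref{blocks}, $\E_IB_I\ge c\theta_k$ in the first case and $\E_IB_I\ge-C\theta_k^2$ in the second.

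The variables $D_I=\ind_{\{I\subset F\}}(B_I-\E_IB_I)$ are martingale differences. Part i) of the lemma implies $\E_Ie^{\lambda D_I}\le e^{C\lambda^2\theta_k^2}$ for all real $\lambda$. The usual maximal inequality for sub-Gaussian variables and (\ref{count}) give
\[
\E\max_{\mathcal Y_{k-1}}\Big|\frac1{n_k}\sum_ID_I\Big|\le C\theta_k\Big(\frac{\log(2\#\mathcal Y_{k-1})}{n_k}\Big)^{1/2}\le CM^{-1/2}\theta_k\ .
\]
Now substitute the actual random history, for which $B_I=\operatorname{av}_I\cos(\xi_k(L+y^k))$. As $\ind_F$ is constant on blocks, (\ref{chain}) yields
\[
\langle\ind_F,c_k\rangle\ge c\theta_k\big(\beta-4\delta\Lambda/\eta^2\big)-C\theta_k^2-CM^{-1/2}\theta_k\ .
\]
This proves (\ref{mean}), with $M$ depending on $\beta$, and $\delta$ depending on $\beta,\eta,\Lambda_0$.

\medskip\noindent{\sc Step 5:} \emph{The sums $S_k=\sum_{j=k_0}^k\theta_jc_j$ satisfy $\|S_k\|\le C\Lambda$.}

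For $j<k$, consider
\[
d_{jk}=\langle c_j,c_k-\Pi_kc_k\rangle=\langle c_j-\Pi_kc_j,c_k\rangle\ .
\]
Applying (\ref{chain}) at the frequencies $\xi_k$ and $\xi_k\pm\xi_j$, we get $|d_{jk}|\le C\theta_k$.

On the other hand, $\E|e^{i\xi L_t}-1|^2\le2t|\psi(\xi)|$, and $X-L$ is $(R+1)$-Lipschitz. Comparing the values of $c_j$ at two times of the same block, we find
\[
\|c_j-\Pi_kc_j\|\le C\min\Big\{1,\ \Big(\frac{|\psi(\xi_j)|}{n_k}\Big)^{1/2}+\frac{\xi_j}{n_k}\Big\}\le C\,\frac{M^{(j-k)/2}}{\theta_k}\ .
\]
Indeed, both $|\psi(\xi_j)|$ and $\xi_j$ are at most $C\xi_jv_j\le CM^jv_k^2=Cn_kM^{j-k}/\theta_k^2$. The geometric mean of our two bounds is $|d_{jk}|\le CM^{(j-k)/4}$, and therefore $\sum_{j<k}\theta_j\theta_k|d_{jk}|\le C\Lambda$.

Let $s=\max_k\|S_k\|$. Expanding the square and using $\|\Pi_kc_k\|\le C\theta_k$, we obtain
\[
s^2\le\Lambda+2\sum_{k>k_0}\theta_k|\langle S_{k-1},\Pi_kc_k\rangle|+2\sum_{j<k}\theta_j\theta_k|d_{jk}|\le C\Lambda+C\Lambda s\ .
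\]
Since $\Lambda\ge1$, it follows that $s\le C\Lambda$.

\medskip\noindent{\sc Step 6:} \emph{The set $A$.}

Let $S(x)=\sum_{k=k_0}^{k_1}\theta_k\cos\xi_kx$. With the constant $c$ of (\ref{mean}), define $A=\{S>c\beta\Lambda/2\}$. This is a finite union of arcs. Since $\int_\T S^2=\Lambda/2$, we have $|A|\le2/(c^2\beta^2\Lambda)$, which is at most $\eta$ if $\Lambda_0$ is large in terms of $\beta$ and $\eta$. By (\ref{mean}), $\langle\ind_F,S(X)\rangle\ge c\beta\Lambda$. Hence
\[
\tfrac12c\beta\Lambda\le\langle\ind_{F\cap\{X\in A\}},S(X)\rangle\le C\Lambda\,\PP\big(F\cap\{X\in A\}\big)^{1/2},
\]
by Step 5. This is the required bound.
\end{proof}

\begin{corollary}\label{boost}
Let $y$ be a simple path and $0<\eta<1$, with $|y'|\le R-\eta$. There are a simple path $\rho$ with $|\rho'|\le\eta$, vanishing at all possible breakpoints of $y$, and a finite union of arcs $A$ with $|A|\le\eta$, such that $\PP(L+y+\rho\notin A)\le\eta$.
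\end{corollary}

\begin{proof}
Start from $\rho=0$ and $A=\emptyset$, and let $K=\lceil2/(\kappa\eta^2)\rceil$. As long as $F=\{L+y+\rho\notin A\}$ has measure greater than $\eta$, apply Proposition \ref{steer} to $y+\rho$ and $F$, with a tolerance $\eta'\le\min(\eta/K,\kappa\eta^2/4)$. Add the new perturbation to $\rho$ and the new set to $A$. By (\ref{stable}), we can take $\eta'$ so small that the new perturbation moves the trajectory out of the previous set $A$ only on a set of $\PP$-measure at most $\kappa\eta^2/4$. Each step then decreases $\PP(F)$ by at least $\kappa\eta^2/2$, so the procedure stops after at most $K$ steps.
\end{proof}

It remains to turn steered paths into solutions. We do so by recording the slope of the path in the list of small sets that it visits.

\begin{theorem}\label{nonunique}
Assume that H1 and H2 hold and that H3 fails. For every $R>0$ there are a Borel set $N\subset\R$ of Lebesgue measure zero and a Borel function $b\colon\R\to[-R,R]$, both $2\pi$-periodic, such that:
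\begin{enumerate}
\item[i)] $b=0$ outside $N$.
\item[ii)] Almost surely, the solutions $y$ of (\ref{ode}) on $[0,1]$ that satisfy $L_t+y_t\in N$ for almost all $t$ are dense in $\K_R$.
\item[iii)] If $R<v_\infty/2$, then $X=L$ is the only adapted solution of (\ref{sde}).
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(\chi^i)_{i\ge1}$ be deterministic simple paths with $\max|(\chi^i)'|<R$, such that every tail of the sequence is dense in $\K_R$. Let $(r_m)_{m\ge1}$ list the rationals of $(-R,R)$, each one infinitely often. We construct, by induction on $m$, simple paths $y^{i,m}$ for $i\le m$, sets $A_m$, and numbers $\eta_m,d_m\in(0,1)$.

At stage $m$, the paths $y^{i,m-1}$ with $i<m$ are known, and we set $y^{m,m-1}=\chi^m$. Choose $\eta_m$ so small that:
\begin{enumerate}
\item[(a)] $m\eta_m\le2^{-m}$, and $\eta_m\le2^{-m}d_j$ for all $j<m$;
\item[(b)] $\eta_m\le2^{-m-1}\big(R-\max|(\chi^i)'|\big)$ for all $i\le m$;
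\item[(c)] $\PP(L+y^{i,m-1}\in B)\le2^{-m}$ for all $i\le m$ and all Borel sets $B\subset\T$ with $|B|\le m\eta_m$.
\end{enumerate}
Condition (c) can be met by absolute continuity. Corollary \ref{boost}, applied to $y^{i,m-1}$ with tolerance $\eta_m$, provides $\rho^{i,m}$ and $A^{i,m}$. Define
\[
A_m=\bigcup_{i\le m}A^{i,m}\ ,\qquad
G^{i,m}=\{(y^{i,m-1})'>r_m\}\ ,\qquad
y^{i,m}=y^{i,m-1}+\ind_{G^{i,m}}\,\rho^{i,m}\ .
\]
The path $y^{i,m}$ is simple, because $\rho^{i,m}$ vanishes at the breakpoints of $y^{i,m-1}$. By (b), its slopes stay in a compact subinterval of $(-R,R)$ that depends only on $i$, and the corollary remains applicable at the next stage. Finally, use (\ref{stable}) to choose $d_m$ with
\[
\PP\big(\operatorname{dist}(L+y^{i,m},\partial A_m)\le d_m\big)\le2^{-m}\ ,\quad i\le m\ .
\]

By (a), as $m\to\infty$ the paths $y^{i,m}$ converge in Lipschitz norm to a limit $y^i\in\K_R$, with
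\[
|y^i-y^{i,m}|\le d_m\ ,\qquad|y^i-\chi^i|\le2^{1-i}\ .
\]
In particular, the sequence $(y^i)$ is dense in $\K_R$ for every $\omega$.

Put $X^i=L+y^i$. For $m\ge i$, the sets $\{X^i\in A_m\}$ and $G^{i,m}$ differ by a set of $\PP$-measure at most $3\cdot2^{-m}$. Indeed, replacing $y^i$ by $y^{i,m}$ costs at most $2^{-m}$, by the choice of $d_m$. On $G^{i,m}$ we then use the corollary, and on its complement we use (c). By the Borel--Cantelli lemma, for $\PP$-almost every $(\omega,t)$ and all sufficiently large $m$,
\begin{equation}\label{code}
X^i_t\in A_m\quad\Longleftrightarrow\quad(y^{i,m-1})'_t>r_m\ .
\end{equation}

Let $N=\limsup_mA_m$, which is a null set since $|A_m|\le2^{-m}$. Define
\[
b(x)=\sup\{r:\ x\in A_m\text{ for infinitely many }m\text{ with }r_m=r\}\ ,
\]
with $b(x)=0$ if there is no such $r$. This function is Borel and periodic, and it satisfies i). For $\PP$-almost every $(\omega,t)$, the slopes in (\ref{code}) converge to $(y^i)'_t\in(-R,R)$. By (\ref{code}), the set defining $b(X^i_t)$ then contains every rational $r\in(-R,(y^i)'_t)$, and no $r>(y^i)'_t$. Hence $X^i_t\in N$ and $b(X^i_t)=(y^i)'_t$. By Fubini's theorem, almost surely every $y^i$ solves (\ref{ode}), and ii) is proved.

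For iii), Lemma \ref{adapted} i) shows that an adapted solution spends no time in $N$, so it equals $L$. Conversely, $L$ spends no time in $N$ and is therefore a solution.
\end{proof}

Theorems \ref{unique} and \ref{nonunique} together give the criterion announced in the introduction.

\begin{corollary}\label{iff}
Under H1 and H2, path-by-path uniqueness holds for every bounded Borel drift if and only if $\int_1^\infty\xi|\psi(\xi)|^{-2}\,d\xi<\infty$.
\end{corollary}

\begin{remarks}\label{rem}\hspace{1pt}
\begin{enumerate}
\item The failure in Theorem \ref{nonunique} is as large as the bound $|b|\le R$ permits, since every solution belongs to $\K_R$.
\item The solutions in ii) do not feel the values of the drift outside $N$. They remain solutions for the drift $b_0\ind_{N^c}+b$, whatever the Borel function $b_0$. If $b_0$ is bounded and $v_\infty=\infty$, Lemma \ref{adapted} shows that this drift has the same adapted solutions as $b_0$.
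\item H2 is used only for non-uniqueness. We do not determine the threshold for strongly asymmetric noises, for which $|\operatorname{Im}\psi|/\re\psi$ is unbounded.
\end{enumerate}
\end{remarks}

\section{The particular case of stable and nearly stable noises}\label{examples}

\subsection{Example: stable noise}

If $L$ is stable of index $\alpha\in(1,2]$, with any skewness, then H1 and H3 hold with $v(\xi)=c\,\xi^{\alpha-1}$. Path-by-path uniqueness therefore holds for every Borel drift of linear growth. In dimension one and for autonomous drifts, this removes the H\"older condition of \cite{Pr}. Adding an independent L\'evy process preserves H1, so the same conclusion holds whenever $L$ has such a stable or Gaussian component. In particular, among L\'evy noises satisfying H1, a bounded drift can produce a gap only for pure jump processes.

For the symmetric Cauchy process, $\psi(\xi)=|\xi|$, and H1 and H2 hold with $v=1$. Taking $R<\frac12$ in Theorem \ref{nonunique}, we obtain a scalar autonomous sde with bounded drift which has a pathwise unique strong solution, while the corresponding ode has infinitely many solutions for almost every path. For $\alpha<1$, even pathwise uniqueness fails for some H\"older drifts \cite{TTW}. The index $\alpha=1$ thus separates the two regimes, and it carries the gap.

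\subsection{Example: logarithmic perturbations of the Cauchy process}

Let $\gamma>0$, and let $L$ be the symmetric pure jump process with L\'evy measure
\[
x^{-2}\big(\log(1/|x|)\big)^\gamma\,\ind_{\{0<|x|<1/2\}}\,dx\ .
\]
A change of variables and dominated convergence give $\psi(\xi)\sim\pi\xi\log^\gamma\xi$ as $\xi\to\infty$. Hence H1 and H2 hold with $v(\xi)=c\log^\gamma(e\xi)$, and $v_\infty=\infty$. Lemma \ref{adapted} and Corollary \ref{iff} yield the following.

\begin{corollary}
For every $\gamma>0$, pathwise uniqueness holds for all bounded Borel drifts. Path-by-path uniqueness holds for all of them if and only if $\gamma>\frac12$.
\end{corollary}

For $0<\gamma\le\frac12$, Remark \ref{rem}(2) shows that every bounded Borel drift agrees almost everywhere with one for which path-by-path uniqueness fails. Observe also that $L$ has local times only if $\int_1^\infty d\xi/\psi(\xi)<\infty$ (see \cite[Theorem V.1]{Be}), that is, only if $\gamma>1$. For $\frac12<\gamma\le1$, Davie's theorem therefore holds for a noise that has no occupation density.

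\end{document}
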